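\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\QED}{\hspace*{\fill}\rule{2.5mm}{2.5mm}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{{\bf g}}
\newcommand{\Rm}{{\bf R}}
\newcommand{\D}{{\bf D}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ep}{\varepsilon}
\newcommand{\s}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\pr}{\partial}
\newcommand{\la}{\lambda}

\begin{document}

\begin{center}
\Large{\bf No local collapsing for the Einstein flow and continuation under $L^2$ curvature bounds}
\end{center}
\begin{center}
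Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.5cm}

{\bf Abstract.} We prove that a constant mean curvature foliation of a spatially compact vacuum space-time can be continued as long as its Bel--Robinson energy stays bounded. Nothing is assumed on the volume radius, the diameter or the lapse. The time of existence given by the bounded $L^2$ curvature theorem also depends on the volume radius, and we show that this quantity cannot tend to zero in finite time. The main step requires no curvature bound: if the energy density is nonnegative and the lapse and mean curvature are bounded, then the isoperimetric constant of the leaves stays bounded below, unless arbitrarily small spheres appear on which $2m/r$ is asymptotically at least $1$. We deduce that, at a singular time, the curvature concentrates on non-collapsed balls.

\section{Introduction}

Let $\s$ be a closed, connected, orientable manifold of dimension three. We study smooth solutions
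\begin{equation}\label{metric}
\g=-n^2dt^2+g_t\quad\textrm{on }[t_0,t_*)\times\s
\end{equation}
of the Einstein vacuum equations ${\bf Ric}=0$ for which the second fundamental form $k$ of the leaves $\s_t=(\s,g_t)$ satisfies $\tr k=t$. We call such a solution a \emph{CMC flow}, and we always assume that
$$t_*<\infty,\qquad 0\notin[t_0,t_*].$$
The flow expands if $t<0$ and contracts if $t>0$, so both time directions are covered. Up to a constant factor, its Bel--Robinson energy is
$$Q(t)=\int_{\s_t}|\Rm|^2,$$
where the curvature tensor $\Rm$ of $\g$ is measured in the Riemannian metric $n^2dt^2+g_t$.

A basic question is which quantities have to blow up when the flow stops. The expected answer is $Q$. This is recorded as a folklore conjecture by Reiris \cite[section 4.2.2]{Re10}. It is also the continuation principle which Klainerman, Rodnianski and Szeftel \cite{KRS} put forward as the primary meaning of the bounded $L^2$ curvature conjecture of \cite{Kl}. Their theorem, which rests on the parametrix of \cite{Sz}, bounds the time of existence for maximal data in terms of the $L^2$ norm of the curvature \emph{and} of the volume radius
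$$r_{vol}(\s_t)=\inf_{x\in\s,\ 0<r\leq1}\frac{|B_r(x)|}{r^3}.$$
The second dependence is an obstacle to iteration. Even when $Q$ is bounded, the volume radius could decrease from one step to the next, and the successive times of existence could have a finite sum. We show that this does not happen, and we obtain the conjecture.

\begin{theorem}\label{main}
A CMC flow on $[t_0,t_*)$ with $\sup_{t<t_*}Q(t)<\infty$ extends smoothly, as a CMC flow, beyond $t_*$.

More precisely, if a CMC flow does not extend beyond $t_*$, then there are $\kappa>0$, times $t_i\to t_*$ and balls $B_{r_i}(x_i)\subset\s_{t_i}$ with $r_i\to0$ such that
\begin{equation}\label{conc}
|B_{r_i}(x_i)|\geq\kappa r_i^3\qquad\textrm{and}\qquad r_i\int_{B_{r_i}(x_i)}|\Rm|^2\geq\kappa.
\end{equation}
\end{theorem}

\begin{remark}
Earlier criteria assume a pointwise bound on $\Rm$ \cite{An01}, a bound on the first order Bel--Robinson energy \cite{Re07}, or bounds on the diameter and the $L^4$ norm of $\Rm$ \cite{Re10}. Others assume that $k$ and $\nabla\log n$ are bounded \cite{KR}, or lie in $L^1_tL^\infty_x$ \cite{Wa}. Under these last assumptions, non-collapsing comes from integrating $\pr_tg=-2nk$ at each point. A bound on $Q$ does not control $k$ pointwise.
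\end{remark}

\begin{remark}
The volume radius of a leaf cannot be estimated from $Q$, the mean curvature and the volume of that leaf. By hyperbolic Dehn filling, there are closed hyperbolic manifolds $(M_j,h_j)$ with bounded volume and $r_{vol}\to0$. Each of them is a leaf of mean curvature $-3$ in the flat space-time $-d\sigma^2+\sigma^2h_j$. What we rule out is that such a degeneration develops in finite time.
\end{remark}

\begin{remark}
Theorem \ref{main} is a continuation criterion. It gives no a priori bound on $Q$, and it does not lower the regularity required in \cite{KRS}. Under the weaker condition $\int Q\,dt<\infty$ we prove non-collapsing, but not continuation.
\end{remark}

The proof has three ingredients.
{\em\begin{enumerate}
\item[{\bf A}] Follow the isoperimetric constant of the leaves. Its time derivative only involves $k$ on an optimal surface. There, the second variation formula and the Hamiltonian constraint bound the mean of $|k|^2$, and the only dangerous term comes from components which are small spheres.
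\item[{\bf B}] Show that, when the isoperimetric constant is small, a small sphere can only occur if the curvature concentrates on a non-collapsed ball.
\item[{\bf C}] Once the leaves are non-collapsed and $Q$ is bounded, construct small maximal hypersurfaces just before $t_*$ and apply the bounded $L^2$ curvature theorem to them.
\end{enumerate}}

Step {\bf A} plays here the role of Perelman's no local collapsing theorem \cite{Pe} for the Ricci flow. The method is closer to that of Hamilton \cite{Ha}, who followed an isoperimetric ratio along the Ricci flow. The rearrangement of the second variation by the Gauss equation is due to Schoen and Yau \cite{SY}, and Bray \cite{Br} applied it to the isoperimetric profile. Reiris \cite{Re10} studied how scalar curvature, $L^2$ Ricci curvature and isoperimetric collapse interact on a fixed manifold, with the CMC flow in view. See also \cite{DS} for asymptotically flat manifolds of small mass. The observation which drives the present paper is that the scalar curvature term in the second variation, usually discarded or bounded from below, is precisely what controls the speed of the Einstein flow. In step {\bf C} we use \cite{KRS} as a black box, in the local form due to Czimek \cite{Cz1,Cz2}.

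In section 2 we state the three results which correspond to these steps. They are proved in sections 3, 4 and 5, and combined in section 6. An integral estimate for $k$ is proved in the appendix.

\section{Main results}

\subsection{The foliation}

For any metric of the form \eqref{metric}, let $T=n^{-1}\pr_t$ and $\pr_tg=-2nk$. We denote by $\D$ the connection of $\g$, and by $\nabla$, $\Ric$, $R$ the connection, Ricci curvature and scalar curvature of $g_t$. By the Hamiltonian constraint, the energy density seen by $T$ is nonnegative if and only if
\begin{equation}\label{wec}
R\geq|k|^2-(\tr k)^2.
\end{equation}
For a CMC flow, \eqref{wec} is an equality, and (see \cite[section 2]{KR})
\begin{equation}\label{adm}
\nabla^ik_{ij}=0,\qquad \pr_tk=-\nabla^2n+n(\Ric+tk-2k\cdot k),\qquad (|k|^2-\Delta)n=1.
\end{equation}
As $|k|^2\geq t^2/3$, the maximum principle gives $0<n\leq3/t^2$. The logarithmic derivative of the volume form is $-nt$. Hence the volume forms of all the leaves of a CMC flow are uniformly comparable.

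\subsection{The isoperimetric constant}

For a metric $g$ on $\s$ we set
\begin{equation}\label{defI}
\I=\inf_\Om\frac{|\pr\Om|}{W(|\Om|)^{2/3}},\qquad W(V)=\frac{V(|\s|-V)}{|\s|},
\end{equation}
where $\Om$ ranges over the sets of finite perimeter with $0<|\Om|<|\s|$. This number is positive and invariant under scaling. It is comparable to the best constant in the Sobolev inequality $\I\inf_c\norm{f-c}_{L^{3/2}}\lesssim\norm{\nabla f}_{L^1}$. As long as $|B_r(x)|\leq|\s|/2$, we have $\frac{d}{dr}|B_r(x)|\geq\I\,(|B_r(x)|/2)^{2/3}$ for almost every $r$. Therefore
\begin{equation}\label{balls}
|B_r(x)|\geq\min\left(\frac{\I^3r^3}{108},\frac{|\s|}{2}\right)\quad\textrm{for all }x\in\s,\ r>0.
\end{equation}

When $|\Om|$ or $|\s\setminus\Om|$ tends to zero, the quotient in \eqref{defI} is asymptotically at least $(36\pi)^{1/3}$ \cite{BM}. Thus the infimum is attained whenever $\I\leq1$. We call a minimizer an \emph{optimal region}. It minimizes area for its volume, so its boundary is a smooth closed orientable surface of constant mean curvature, possibly disconnected.

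A \emph{$\delta$-neck} is an embedded two-sphere $S\subset\s_t$ whose mean curvature $H$ in $\s_t$ is constant and satisfies $\int_SH^2\leq\delta$. If $r$ is its area radius and $m$ its Hawking mass, then
$$\frac{2m}{r}=1-\frac1{16\pi}\int_S\big(H^2-(\tr_Sk)^2\big)\geq1-\frac{\delta}{16\pi}.$$

\subsection{Statement of the results}

We write $\I(t)$ for the isoperimetric constant of $\s_t$, and
$$\bar n(t)=\max_{\s_t}n,\qquad\bar\tau(t)=\max_{\s_t}|\tr k|.$$
The first theorem assumes neither vacuum, nor constant mean curvature, nor any curvature bound.

\begin{theorem}\label{th1}
Let $\g$ be a smooth metric \eqref{metric} which satisfies \eqref{wec}, and let $0<\delta\leq1$. Assume that all $\delta$-necks in $\s_t$ have area at least $\rho(t)^2$, where $\rho>0$ is measurable. Then
\begin{equation}\label{th1eq}
\I(t)\geq\min(\I(t_0),\delta^{1/3})\exp\left(-\int_{t_0}^t\bar n\Big(3\bar\tau+\frac8\rho+\frac2{|\s_s|^{1/3}}\Big)ds\right).
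\end{equation}
In particular, if $t_*<\infty$ and $\bar n$, $\bar\tau$ are bounded, then either $\inf_t\I(t)>0$, or there are $t_i\to t_*$ and $\frac1i$-necks in $\s_{t_i}$ whose areas tend to zero.
\end{theorem}

Let $0<\ep_0\leq1$ be the universal constant of Proposition \ref{nosphere} below. A leaf $\s_t$ of a CMC flow is called \emph{$\rho$-regular} if $|t|\rho\leq1$ and if, for every ball of radius $r\leq\rho$ in $\s_t$,
\begin{equation}\label{reg}
|B_r(x)|\geq\ep_0r^3\quad\Longrightarrow\quad r\int_{B_r(x)}|\Rm|^2\leq\ep_0.
\end{equation}
Nothing is required of collapsed balls. Every leaf is $\rho$-regular with $\rho=\min(1/|t|,\ep_0/Q(t))$.

\begin{theorem}\label{th2}
Consider a CMC flow whose leaves are $\rho(t)$-regular, where $\rho>0$ is measurable. Then
\begin{equation}\label{th2eq}
\I(t)\geq\min(\I(t_0),\ep_0)\exp\left(-\int_{t_0}^t\frac3{s^2}\Big(3|s|+\frac8{\sqrt{\ep_0}\,\rho}+\frac2{|\s_s|^{1/3}}\Big)ds\right).
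\end{equation}
In particular, if $\int_{t_0}^{t_*}Q(t)dt<\infty$, then $\I(t)$ and $r_{vol}(\s_t)$ are bounded below on $[t_0,t_*)$.
\end{theorem}

\begin{theorem}\label{th3}
A CMC flow with $\sup_tQ(t)<\infty$ and $\inf_t\I(t)>0$ extends smoothly, as a CMC flow, beyond $t_*$.
\end{theorem}

\subsection{Results used from the literature}

Besides standard elliptic theory \cite{GT}, we use the following four results. We denote by $\Ric_-$ the negative part of the lowest Ricci eigenvalue.

\begin{theorem}[Petersen--Wei \cite{PW1,PW2}]\label{pw}
There is a universal $C$ such that, on a complete Riemannian three-manifold and for $0<r\leq L$,
$$\left(\frac{|B_L(x)|}{L^3}\right)^{1/4}\leq\left(\frac{|B_r(x)|}{r^3}\right)^{1/4}+C\left(L\int_{B_L(x)}|\Ric_-|^2\right)^{1/4}.$$
\end{theorem}

\begin{theorem}[Anderson \cite{An90,An97}, see also \cite{Pt}]\label{harm}
Let $x$ be a point of a complete Riemannian three-manifold. Assume that $\int_{B_2(x)}|\Ric|^2\leq\Lambda$, and that $|B_s(y)|\geq\Lambda^{-1}s^3$ for $y\in B_1(x)$ and $s\leq1$. For any $\vartheta>0$ there is a harmonic chart centered at $x$, onto a Euclidean ball of radius $r(\Lambda,\vartheta)>0$, in which $|g_{ab}-\delta_{ab}|\leq\vartheta$ and $\norm{g_{ab}}_{W^{2,2}}\leq C(\Lambda,\vartheta)$.

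A pointed sequence which satisfies these assumptions uniformly at bounded distance from the base points has a subsequence converging in the pointed $C^{0,\alpha}$ topology, for $\alpha<1/2$. If the $L^2$ norm of $\Ric$ on balls of any fixed radius tends to zero, the limit is a complete flat manifold.
\end{theorem}

The next statement combines compactness for almost minimizers of perimeter \cite{Ma} with their $\ep$-regularity for H\"older continuous coefficients \cite{Bo,DuS,Si}.

\begin{theorem}\label{gmt}
Let $g_i$ be metrics on an exhaustion of a three-manifold, converging in $C^{0,\alpha}_{loc}$ to a smooth metric. Let $\Om_i$ be open sets with $C^1$ boundary. Assume that a compactly supported modification $\Om'$ of $\Om_i$ lowers the $g_i$-perimeter by at most $\mu_i|\Om_i\triangle\Om'|$, where $\mu_i\to0$. Then a subsequence converges in $L^1_{loc}$ to a set $\Om_\infty$ which minimizes perimeter under compactly supported modifications. Its boundary is smooth, and $\pr\Om_i\to\pr\Om_\infty$ locally in $C^1$, with multiplicity one.
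\end{theorem}

Finally, we need the bounded $L^2$ curvature theorem for small data \cite{KRS}, together with the extension theorem of \cite{Cz1}. They are combined in \cite[section 3]{Cz2}. The bound on the lapse follows from the maximum principle and the estimate $\norm{n-1}_{L^\infty}\lesssim\ep$ which is part of \cite{KRS,Sz}.

\begin{theorem}\label{krs}
There is $\ep_*>0$ with the following property. Let $(\bar g,\bar k)$ be smooth maximal vacuum data on the closed unit ball of $\R^3$, with
$$\norm{\bar g_{ab}-\delta_{ab}}_{H^2}+\norm{\bar k_{ab}}_{H^1}\leq\ep_*.$$
Then $(\bar g,\bar k)$ extends to smooth asymptotically flat maximal data on $\R^3$. The maximal development of the extension contains a smooth foliation by maximal Cauchy hypersurfaces $\{t'=c\}$, $0\leq c\leq1$, which starts from the initial one and has lapse $1/2\leq n'\leq1$.
\end{theorem}

\section{Proof of Theorem \ref{th1}}

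\subsection{The basic computation}

\begin{lemma}\label{basic}
Let $\Om$ be an optimal region for a metric on $\s$, and let $H$ and $\chi$ be the mean curvature and the Euler characteristic of $\pr\Om$. Then
\begin{equation}\label{willmore}
\int_{\pr\Om}H^2\leq\frac49\I^3,
\end{equation}
\begin{equation}\label{scal}
\int_{\pr\Om}R\leq4\pi\chi+2\I^2|\s|^{-2/3}|\pr\Om|.
\end{equation}
Moreover, there is $\mu$ with $\mu^2|\pr\Om|=\I^3$ such that every set $\Om'$ of finite perimeter satisfies
\begin{equation}\label{almost}
|\pr\Om|\leq|\pr\Om'|+\mu|\Om\triangle\Om'|.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Let $F=\I W^{2/3}$. Move $\pr\Om$ by a signed distance $\sigma$ along its outer unit normal $\nu$, and let $A(\sigma)$ and $V(\sigma)$ be the resulting area and enclosed volume. If $\theta$ is the second fundamental form of $\pr\Om$, then at $\sigma=0$
$$V'=A,\qquad A'=V''=HA,\qquad A''=\int_{\pr\Om}\big(H^2-|\theta|^2-\Ric(\nu,\nu)\big).$$
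The function $A-F(V)$ is nonnegative and vanishes at $\sigma=0$. Thus
\begin{equation}\label{second}
A=F,\qquad H=F',\qquad\int_{\pr\Om}\big(|\theta|^2+\Ric(\nu,\nu)\big)\leq-FF''A.
\end{equation}
We have $|W'|\leq1$, $W''=-2/|\s|$ and $W\leq|\s|/4$. Hence $H^2A=\frac49\I^3(W')^2$, which gives \eqref{willmore}, and
$$-FF''=\frac12H^2+\frac43\,\frac{\I^2W^{1/3}}{|\s|}\leq\frac12H^2+\I^2|\s|^{-2/3}.$$
Let $K$ be the Gauss curvature of $\pr\Om$. The Gauss equation and $|\theta|^2\geq H^2/2$ give
$$|\theta|^2+\Ric(\nu,\nu)=\frac12\big(R+|\theta|^2+H^2\big)-K\geq\frac12R+\frac34H^2-K.$$
Insert the last two inequalities in \eqref{second}. Since $\frac34>\frac12$, the terms in $H^2$ can be dropped, and the Gauss--Bonnet formula yields \eqref{scal}.

Finally, let $w=W(|\Om|)$. Since $W$ is $1$-Lipschitz and $(1-x)_+^{2/3}\geq1-x$ for $x\geq0$,
$$|\pr\Om'|\geq\I\big(w-|\Om\triangle\Om'|\big)_+^{2/3}\geq\I w^{2/3}-\I w^{-1/3}|\Om\triangle\Om'|.$$
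This is \eqref{almost} with $\mu=\I w^{-1/3}$. \QED

\subsection{Evolution of the isoperimetric constant}

\begin{proposition}\label{evol}
Let $\g$ satisfy \eqref{wec}, let $0<\iota\leq1$, and let $\rho>0$ be measurable. Assume that, whenever $\I(t)\leq\iota$, every spherical boundary component of an optimal region in $\s_t$ has area at least $\rho(t)^2$. Then
$$\I(t)\geq\min(\I(t_0),\iota)\exp\left(-\int_{t_0}^t\bar n\Big(3\bar\tau+\frac8\rho+\frac2{|\s_s|^{1/3}}\Big)ds\right).$$
\end{proposition}

\noindent{\bf Proof.} On a compact time interval we have $g_{t'}\leq e^{C|t-t'|}g_t$, so $\log\I$ is locally Lipschitz. Let $t>t_0$ be a point of differentiability with $\I(t)\leq\iota$, and let $\Om$ be optimal for $g_t$. Keep $\Om\subset\s$ fixed and let the time vary. Its quotient \eqref{defI} is at least $\I$, with equality at time $t$. The two functions therefore have the same derivative at $t$.

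We have $W^{-1}=|\Om|^{-1}+|\s\setminus\Om|^{-1}$, and both volumes have logarithmic derivative at most $\bar n\bar\tau$ in absolute value. So the same is true of $W$. Also,
$$\frac{d}{dt}|\pr\Om|=-\int_{\pr\Om}n\,\tr_{\pr\Om}k,\qquad|\tr_{\pr\Om}k|\leq\sqrt2\,|k|.$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{dI}
\left|\frac{d}{dt}\log\I\right|\leq\sqrt2\,\bar n\left(\frac1{|\pr\Om|}\int_{\pr\Om}|k|^2\right)^{1/2}+\frac23\bar n\bar\tau.
\end{equation}
The surface $\pr\Om$ has at most $|\pr\Om|/\rho^2$ spherical components, and the others have nonpositive Euler characteristic. Thus $\chi\leq2|\pr\Om|/\rho^2$. Now \eqref{wec}, \eqref{scal} and $\I\leq1$ give
$$\frac1{|\pr\Om|}\int_{\pr\Om}|k|^2\leq\bar\tau^2+\frac{8\pi}{\rho^2}+\frac2{|\s_t|^{2/3}}.$$
Together with \eqref{dI}, this shows that
$$\left|\frac{d}{dt}\log\I\right|\leq\bar n\Big(3\bar\tau+\frac8\rho+\frac2{|\s_t|^{1/3}}\Big)\quad\textrm{almost everywhere on }\{\I\leq\iota\}.$$
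If $\I(t)<\iota$, integrate this from the last earlier time at which $\I=\iota$, or from $t_0$ if there is none. \QED

\subsection{End of the proof of Theorem \ref{th1}}

If $\I(t)\leq\delta^{1/3}$, then by \eqref{willmore} each spherical boundary component of an optimal region is a $\delta$-neck. So \eqref{th1eq} is Proposition \ref{evol} with $\iota=\delta^{1/3}$.

Assume now that $t_*<\infty$ and that $\bar n$, $\bar\tau$ are bounded. Then $|\s_t|$ is bounded below. Suppose that for some large $i$ there is no $\frac1i$-neck of area less than $\frac1i$ at times $t\geq t_*-\frac1i$. Then \eqref{th1eq}, applied on this interval with $\rho=i^{-1/2}$, bounds $\I$ from below. This proves the alternative. \QED

\section{Proof of Theorem \ref{th2}}

\subsection{Structure of the proof}

The theorem is a consequence of the following statement on a single leaf.

\begin{proposition}\label{nosphere}
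There is a universal $0<\ep_0\leq1$ such that the following holds. If a leaf of a CMC flow is $\rho$-regular and has $\I\leq\ep_0$, then every spherical boundary component of an optimal region has area at least $\ep_0\rho^2$.
\end{proposition}

Indeed, \eqref{th2eq} is then Proposition \ref{evol} with $\iota=\ep_0$, with $\sqrt{\ep_0}\,\rho$ in place of $\rho$, and with $\bar n\leq3/t^2$, $\bar\tau=|t|$. For the last assertion of the theorem, take $\rho=\min(1/|t|,\ep_0/Q)$ and use \eqref{balls}.

To pass from the curvature of space-time to that of a leaf, we use the next lemma. It is a localized form of a classical identity (compare \cite[section 8]{KR}), and its proof is given in Appendix A.

\begin{lemma}\label{boch}
On a space-like hypersurface of constant mean curvature $\tau$ in a vacuum space-time,
\begin{equation}\label{riclow}
|\Ric_-|\leq C(|\Rm|+\tau^2),
\end{equation}
and every compactly supported Lipschitz function $\varphi\geq0$ satisfies
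\begin{equation}\label{bocheq}
\int\varphi^4\big(|\nabla k|^2+|k|^4+|\Ric|^2\big)\leq C\int\varphi^4\big(|\Rm|^2+\tau^4\big)+C\int\varphi^2|\nabla\varphi|^2|k|^2.
\end{equation}
Here $C$ is universal. The last integral may be replaced by $\int|\nabla\varphi|^4$.
\end{lemma}

\subsection{Proof of Proposition \ref{nosphere}}

Suppose that the proposition is false. Then there are $\ep_i\to0$ and leaves $(\s_i,g_i)$ of mean curvature $\tau_i$, which are $\rho_i$-regular with $\ep_i$ in place of $\ep_0$, and have $\I_i\leq\ep_i$. They contain optimal regions $\Om_i$, and spherical components $S_i\subset\pr\Om_i$ with $|S_i|<\ep_i\rho_i^2$. We pass to subsequences without further mention.

\subsubsection{Step 1: choice of a point and a scale}

Pick any $p_i\in S_i$, and let $z_i\in S_i$ be a point \emph{farthest from $p_i$} for the intrinsic distance $d_i$ of $S_i$. The ratio $|B_r(z_i)|/r^3$ is continuous in $r$. It tends to $4\pi/3$ as $r\to0$ and to $0$ as $r\to\infty$. Let $\ell_i$ be the first radius at which it equals $1$, and set
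$$s_i=\min\big(\ell_i,\ \ep_i^{-1/4}|S_i|^{1/2}\big).$$
If $\mu_i$ is the constant in \eqref{almost}, then
$$s_i\leq\ep_i^{1/4}\rho_i,\qquad\mu_is_i\leq\ep_i^{-1/4}\mu_i|\pr\Om_i|^{1/2}=\ep_i^{-1/4}\I_i^{3/2}\to0.$$
We rescale so that $s_i=1$. We then have
$$|B_1(z_i)|\geq1,\qquad\rho_i\to\infty,\qquad\tau_i\to0,\qquad\mu_i\to0.$$

\subsubsection{Step 2: the ambient limit is flat}

Fix $L\geq1$. For large $i$ we have $L\leq\rho_i$ and $|B_L(z_i)|\geq1\geq\ep_iL^3$. So \eqref{reg} gives
$$\int_{B_L(z_i)}|\Rm|^2\to0\quad\textrm{for every }L.$$
Apply Theorem \ref{pw} with $r\to0$, use \eqref{riclow}, and absorb the term containing $\tau_i^4|B_L(z_i)|$ in the left-hand side. This yields $\limsup_i|B_L(z_i)|\leq\frac{4\pi}3L^3$.

Next, take in Lemma \ref{boch} a function $\varphi$ equal to $1$ on $B_L(z_i)$, vanishing outside $B_{2L}(z_i)$, and with $|\nabla\varphi|\leq1/L$. We obtain
$$\limsup_i\int_{B_L(z_i)}|\Ric|^2\leq\frac CL.$$
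The left-hand side is nondecreasing in $L$, so it vanishes for all $L$.

If $y\in B_L(z_i)$, then $|B_{L+1}(y)|\geq1$. By Theorem \ref{pw}, $|B_r(y)|\geq c(L)r^3$ for $r\leq1$ and $i$ large. Theorem \ref{harm} now shows that $(\s_i,g_i,z_i)$ converges in $C^{0,\alpha}$ to a complete, orientable, flat manifold $(M,z)$.

\subsubsection{Step 3: the limit surface is a cylinder}

By \eqref{almost} and Theorem \ref{gmt}, $\Om_i$ converges to a perimeter minimizing set $\Om_\infty\subset M$. The boundaries converge locally in $C^1$ with multiplicity one, and $z\in\pr\Om_\infty$. Let $S$ be the component of $\pr\Om_\infty$ through $z$. Any connected compact piece of $S$ which contains $z$ is a $C^1$ limit of pieces of $S_i$.

In particular $|S_i|$ is bounded below in the rescaled metric. Now if $s_i<\ell_i$, this rescaled area equals $\ep_i^{1/2}$. Hence $s_i=\ell_i$ for large $i$, and $|B_1(z)|=1$. So $M$ is not $\R^3$. By the Bieberbach theorems, $M$ is a flat vector bundle over a closed flat manifold of positive dimension. Thus $|B_L(z)|\leq CL^2$ for $L\geq1$.

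Comparing $\Om_\infty$ with $\Om_\infty\setminus B_r(z)$ gives $|S\cap B_r(z)|\leq\frac d{dr}|B_r(z)|$ for almost every $r$. Averaging over $L\leq r\leq2L$, we find
\begin{equation}\label{linear}
|S\cap B_L(z)|\leq L^{-1}|B_{2L}(z)|\leq CL.
\end{equation}

The surface $S$ is complete, two-sided, minimal and stable. Its universal cover is then a complete stable minimal surface immersed in $\R^3$, hence a plane \cite{FS}. So $S$ is flat. Being orientable, it is a plane, a cylinder or a torus. It is not a plane, by \eqref{linear}. It is not a torus, since $S_i$ would then be a torus for large $i$. Therefore $S$ is a flat cylinder. Let $\la$ be its circumference.

\subsubsection{Step 4: the contradiction}

Consider the annulus $(\R/\la\mathbb Z)\times[-3\la,3\la]\subset S$ whose middle circle passes through $z$. It embeds in $S_i$ by maps whose Lipschitz distortion tends to $1$, and the image of $z$ is at $d_i$-distance $o(1)$ from $z_i$. Let $c_i$ be the image of the middle circle, and let $w_i^\pm$ be the images of two points at heights $\pm2\la$. Then
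$$d_i(w_i^\pm,c_i)\geq2\la-o(1),\qquad\max_{x\in c_i}d_i(x,z_i)\leq\frac\la2+o(1).$$
Since $S_i$ is a sphere, $c_i$ separates $w_i^+$ from $w_i^-$. For one of these two points, say $w_i$, every path in $S_i$ from $p_i$ to $w_i$ must therefore meet $c_i$. It follows that
$$d_i(p_i,w_i)\geq d_i(p_i,c_i)+d_i(c_i,w_i)\geq d_i(p_i,z_i)+\frac{3\la}2-o(1).$$
This contradicts the choice of $z_i$. Proposition \ref{nosphere} is proved, and with it Theorem \ref{th2}. \QED

\section{Proof of Theorem \ref{th3}}

Theorem \ref{krs} applies to maximal data, and the leaves $\s_t$ are not maximal. We will foliate a small region just before $t_*$ by maximal hypersurfaces. Since $Q$ is bounded at all times, one of them will have small curvature in $L^2$.

In this section a dot denotes $\pr_t$ at a fixed point of $\s$. Sobolev norms on $\s_t$ are defined with $\nabla$. Constants in $\lesssim$ may depend on the flow, but not on $t$, nor on the time $t_1$ and the point $p$ introduced below. By \eqref{balls} and Lemma \ref{boch} with $\varphi=1$,
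\begin{equation}\label{slice}
r_{vol}(\s_t)\gtrsim1,\qquad\norm{\Ric}_{L^2}+\norm{k}_{W^{1,2}}\lesssim1.
\end{equation}
The volume is bounded, so each $\s_t$ is covered by a bounded number of the charts of Theorem \ref{harm}. The Sobolev embeddings thus hold with uniform constants.

\subsection{Structure of the proof}

\subsubsection{Step 1: space-time coordinates}

Fix $p\in\s$ and $t_1<t_*$, and set
$$\eta=\frac1{40},\qquad r=\frac{n(t_1,p)(t_*-t_1)}{\eta},\qquad\ep=r^{1/2}.$$
Note that $\ep\to0$ as $t_1\to t_*$. From now on $B_a$ is the Euclidean ball of radius $a$ centered at $0$, and ${\bf m}$ is the Minkowski metric.

\begin{proposition}\label{coord}
If $t_1$ is close enough to $t_*$, there is a smooth chart with range $[0,\eta)\times B_4$ and coordinates $(z^0,z)$, such that $(t_1,p)$ is the origin and $z^0=\eta(t-t_1)/(t_*-t_1)$. In this chart the rescaled metric $r^{-2}\g$, which we still denote by $\g$, and its Christoffel symbols satisfy
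\begin{equation}\label{c1}
|\g_{\mu\nu}-{\bf m}_{\mu\nu}|\lesssim\ep,\qquad|\Gamma|+|\pr\g|\lesssim\phi,
\end{equation}
for a function $\phi\geq0$ such that, with $\psi(z)=\sup_{z^0}\phi(z^0,z)$,
\begin{equation}\label{c2}
\sup_{z^0}\Big(\norm{\phi}_{L^6(B_4)}+\norm{\Rm}_{L^2(B_4)}\Big)+\norm{\psi}_{L^4(B_4)}\lesssim\ep.
\end{equation}
\end{proposition}

\subsubsection{Step 2: a maximal hypersurface}

\begin{proposition}\label{maximal}
If $t_1$ is close enough to $t_*$, there is a smooth function $u$ on $\bar B_3$, with $\eta/4\leq u\leq3\eta/4$ and $|Du|\lesssim\ep$, whose graph $z^0=u(z)$ is maximal. Over $B_2$, the graph has coordinates $\tilde z$ with $\norm{\tilde z-z}_{C^1}\lesssim\ep$, in which the induced data $(\bar g,\bar k)$ satisfy
$$\norm{\bar g_{ab}-\delta_{ab}}_{H^2(|\tilde z|<1)}+\norm{\bar k_{ab}}_{H^1(|\tilde z|<1)}\lesssim\ep.$$
\end{proposition}

\subsubsection{Step 3: pointwise bounds on the curvature}

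\begin{proposition}\label{point}
Every $p\in\s$ has a neighborhood $U$ such that $|\D^m\Rm|$ is bounded on $[t_0,t_*)\times U$ for each $m\geq0$.
\end{proposition}

The three propositions are proved in sections \ref{seccoord}, \ref{secmax} and \ref{secpoint}.

\subsubsection{Proof of Theorem \ref{th3}}

Since $\s$ is compact, all the $|\D^m\Rm|$ are bounded on $[t_0,t_*)\times\s$. The equation $\nabla^ik_{ij}=0$, the condition $\tr k=t$ and the Codazzi equation form an elliptic system for $k$, with source $\Rm$. In the harmonic charts of $\s_t$, the Christoffel symbols and $k$ are bounded in $L^6$. Elliptic estimates bound $k$ first in $W^{1,3}$, and then in $W^{1,4}\subset L^\infty$. By the Gauss equation $\Ric$ is bounded.

The tangential derivatives of order $m$ of the components of $\Rm$ are controlled by $\D^j\Rm$, $j\leq m$, and $\nabla^jk$, $j<m$. Iterating the elliptic estimates for $g$, $k$ and $n$, we find that $\nabla^m\Ric$, $\nabla^mk$ and $\nabla^mn$ are bounded for all $m$. By $\dot g=-2nk$ and \eqref{adm}, $(g,k,n)$ extends smoothly to $t=t_*$.

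The data at $t_*$ have a smooth vacuum development. As $t_*\neq0$, the operator $|k|^2-\Delta$ is invertible. The implicit function theorem then gives a foliation with $\tr k=t$ near the initial hypersurface of that development. The equations $\dot g=-2nk$ and \eqref{adm} determine all time derivatives at $t_*$ from the data. The two flows therefore fit together smoothly. \QED

\subsection{Proof of Proposition \ref{coord}}\label{seccoord}

\subsubsection{Elliptic estimates}

For a fixed $\la>0$, let $\G=(1-\la^2\Delta)^{-1}$ on $\s_t$. It is a contraction on every $L^q$. In harmonic charts $\Delta=g^{ab}\pr_a\pr_b$, with coefficients bounded in $W^{2,2}\subset W^{1,6}\cap C^{0,1/2}$. Hence, with constants depending on $\la$,
\begin{equation}\label{ell}
\norm{\G f}_{W^{2,q}}\lesssim\norm{f}_{L^q}\quad(3/2\leq q\leq6),\qquad\norm{\G f}_{W^{3,2}}\lesssim\norm{f}_{W^{1,2}}.
\end{equation}
We write $F\in\X$ if $|F|$ is bounded by a fixed finite sum of products $|f||w|$ with $\norm{f}_{L^2}\norm{w}_{W^{1,2}}\lesssim1$. Such an $F$ is bounded in $L^{3/2}$. The kernel of $\G$ is positive and $\lesssim d(x,x')^{-1}$, so Hardy's inequality and \eqref{ell} give
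\begin{equation}\label{X}
F\in\X\quad\Longrightarrow\quad\norm{\G|F|}_{L^\infty}+\norm{\G F}_{W^{2,3/2}}\lesssim1.
\end{equation}

\subsubsection{The lapse}

Since $n\lesssim1$ and $|k|^2$ is bounded in $L^3$, the lapse equation bounds $n$ in $W^{2,3}$. Integrating that equation gives $|\s_t|=\int|k|^2n\lesssim\norm{n}_{L^1}^{1/2}$. The weak Harnack inequality, applied along a chain of charts, yields $n\gtrsim1$. Let $\dot\gamma$ denote the time derivative of the connection of $g_t$, so that $|\dot\gamma|\lesssim|\nabla(nk)|$. By \eqref{adm} and \eqref{slice},
\begin{equation}\label{n1}
n\sim1,\qquad\norm{n}_{W^{2,3}}+\norm{\dot k}_{L^2}+\norm{\dot\gamma}_{L^2}\lesssim1.
\end{equation}
Using $\nabla^ik_{ij}=0$ and $\tr k=t$, the time derivative of the operator $\Delta$ is
\begin{equation}\label{dlap}
\dot\Delta f=2nk^{ij}\nabla_i\nabla_jf+(2k^{ij}\nabla_in-t\nabla^jn)\nabla_jf.
\end{equation}
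Therefore
$$(|k|^2-\Delta)\dot n=\dot\Delta n-n\,\pr_t|k|^2=O\big(|k|(|\nabla^2n|+|\nabla n|^2+|\dot k|+|k|^2)\big)\in\X.$$
As $|k|^2\geq t^2/3\gtrsim1$, the maximum principle and \eqref{X} show that $\dot n$ is bounded. Then $\Delta\dot n$ is bounded in $L^{3/2}$, and we obtain
\begin{equation}\label{n2}
\norm{\dot n}_{L^\infty}+\norm{\nabla\dot n}_{L^3}\lesssim1.
\end{equation}
Differentiating the coefficients in \eqref{dlap} once more, we get
\begin{equation}\label{ddlap}
|\ddot\Delta f|\lesssim F_1|\nabla^2f|+F_2|\nabla f|,
\end{equation}
where $F_1=1+|\dot k|+|k|^2$ is bounded in $L^2$, and
$$F_2=|k||\dot\gamma|+F_1|\nabla n|+|k||\nabla\dot n|\in\X.$$

\subsubsection{The spatial coordinates}

Take a harmonic chart $x$ of $\s_{t_1}$, centered at $p$, onto $B_{4r_0}$, where $r_0\gtrsim1$ and the matrix $(g^{ab})$ is within $10^{-3}$ of the identity. Let $\chi_0,\chi_1$ be fixed cut-off functions, with $\chi_0=1$ on $B_{r_0}$ and supported in $B_{2r_0}$, and $\chi_1=1$ on $B_{2r_0}$ and supported in $B_{3r_0}$. We regard
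$$f=(\chi_0(x),\ \chi_1(x)x)$$
as a time independent map $\s\to\R\times\R^3$. It is bounded, and $\Delta f$ is bounded at time $t_1$. On each $\s_t$ we define
$$w=\G f,\qquad Y=(\zeta,y)=\G w.$$

At time $t_1$ we have $Y-f=\la^2(\G+\G^2)\Delta f$. So $\norm{Y-f}_{L^\infty}\lesssim\la^2$ and $\norm{\Delta(Y-f)}_{L^\infty}\lesssim1$, uniformly in $\la$. By interpolation, $\norm{Y-f}_{C^1}\to0$ as $\la\to0$, uniformly in $t_1$ and $p$. Let $G^{ab}=g(\nabla y^a,\nabla y^b)$. We fix $\la$ so small that, at time $t_1$:
\begin{itemize}
\item on $\{\zeta>1/4\}$ we have $|G-I|\leq10^{-2}$;
\item $y$ is a diffeomorphism from $\{\zeta>1/4,\ |y|<r_0/2\}$ onto $B_{r_0/2}$, and $\zeta>0.9$ on that set;
\item $p$ belongs to that set, and $|y(p)|\leq r_0/16$.
\end{itemize}

We now estimate $Y$ for $t_1\leq t<t_*$. By \eqref{ell}, $w$ is bounded in $W^{2,6}$ and $Y$ is bounded in $W^{2,6}\cap W^{3,2}$. Differentiation gives
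$$\dot w=\la^2\G\dot\Delta w,\qquad\ddot w=\la^2\G(2\dot\Delta\dot w+\ddot\Delta w),$$
$$\dot Y=\G(\dot w+\la^2\dot\Delta Y),\qquad\ddot Y=\G(\ddot w+2\la^2\dot\Delta\dot Y+\la^2\ddot\Delta Y).$$
By \eqref{dlap}, $\dot\Delta$ maps $W^{2,6}$ to $L^3$ and $W^{2,3}$ to $L^2$. So $\dot w$ and $\dot Y$ are bounded in $W^{2,3}$. By \eqref{ddlap}, $\ddot\Delta w$ is bounded in $L^{3/2}$, so $\ddot w$ is bounded in $W^{2,3/2}\subset L^2$. Also $\ddot\Delta Y\in\X$, because $\nabla^2Y$ is bounded in $W^{1,2}$ and $\nabla Y$ in $L^\infty$. Using \eqref{X}, we conclude that
\begin{equation}\label{Y}
\norm{Y}_{W^{3,2}}+\norm{\dot Y}_{W^{2,3}}+\norm{\ddot Y}_{L^\infty}+\norm{\nabla\ddot Y}_{L^3}\lesssim1.
\end{equation}

Let $t_*-t_1$ be small, and let
$$\mathcal V=\{t_1\leq t<t_*,\ \zeta>1/2,\ |y|<r_0/4\}.$$
Since $\dot Y$ is bounded, $\zeta(t_1)>1/4$ wherever $\zeta(t)>1/2$, and $\zeta>0.8$ wherever $\zeta\geq1/2$ and $|y|\leq r_0/4$. Since $\dot G$ is bounded in $L^2$, the difference $G(t)-G(t_1)$ is $O(t_*-t_1)$ in $L^2$.

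On the other hand, $G(t)$ and $\zeta(t)$ are uniformly H\"older continuous on $\s_t$. If we had $|G-I|>1/10$ at a point of $\mathcal V$, then $|G(t)-G(t_1)|>1/20$ on a ball of $\s_t$ of fixed radius, whose volume is bounded below. This is impossible, so $|G-I|\leq1/10$ on $\mathcal V$.

It follows that $(t,y):\mathcal V\to[t_1,t_*)\times B_{r_0/4}$ is a local diffeomorphism. It is proper, because $\zeta$ stays away from $1/2$. Hence it is a covering, and it has one sheet since this is true at time $t_1$.

\subsubsection{The Christoffel symbols}

The inverse metric in the chart $(t,y)$ has components
$$\g^{00}=-n^{-2},\qquad\g^{0a}=-n^{-2}\dot y^a,\qquad\g^{ab}=G^{ab}-n^{-2}\dot y^a\dot y^b.$$
It is bounded, and so is its inverse. Up to sign, the Christoffel symbols are the components of $\D^2t$ and $\D^2y^a$. For any function $h$ and $X,X'$ tangent to $\s_t$,
$$\D^2h(X,X')=\nabla^2h(X,X')+k(X,X')Th,\qquad\D^2h(X,T)=X(Th)+k(X,\nabla h),$$
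$$\D^2h(T,T)=T(Th)-n^{-1}\nabla n\cdot\nabla h.$$
Since $\dot n$, $\nabla y$, $\dot y$ and $\ddot y$ are bounded, the Christoffel symbols are $O(\Phi)$, where
$$\Phi=1+|k|+|\nabla n|+|\nabla^2y|+|\nabla\dot y|.$$
Moreover,
$$|\dot\Phi|\lesssim|k|\Phi+|\dot k|+|\nabla\dot n|+|\nabla^2\dot y|+|\dot\gamma|+|\nabla\ddot y|.$$
From \eqref{slice}, \eqref{n1}, \eqref{n2} and \eqref{Y} we deduce that, on each $\s_t$,
\begin{equation}\label{Phi}
\norm{\Phi}_{L^6}+\norm{\nabla\Phi}_{L^2}+\norm{\dot\Phi}_{L^2}\lesssim1.
\end{equation}

\subsubsection{End of the proof of Proposition \ref{coord}}

Let $o=(t_1,p)$, and define
$$z^0=\frac{n(o)(t-t_1)}r,\qquad z=\frac1rG(o)^{-1/2}\big(y-y(o)-\dot y(o)(t-t_1)\big),\qquad\phi=r\Phi.$$
For small $r$, the region $[0,\eta)\times B_4$ lies in $\mathcal V$. The components of $r^{-2}\g$ are bounded, and they equal ${\bf m}_{\mu\nu}$ at the origin. The second bound of \eqref{c1} follows by scaling. So does the bound
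$$\norm{\phi}_{L^6(B_4)}+\norm{\pr\phi}_{L^2(B_4)}+\norm{\Rm}_{L^2(B_4)}\lesssim r^{1/2}=\ep$$
for each value of $z^0$, by \eqref{Phi} and the bound on $Q$. Next,
$$\int_{B_4}\psi^4\leq\int_{B_4}\phi(0,z)^4+4\int_0^\eta\!\!\int_{B_4}\phi^3|\pr_0\phi|\lesssim\ep^4,$$
which completes \eqref{c2}. Finally, $\g_{\mu\nu}$ oscillates by $O(\ep)$ on each slice by Morrey's inequality, and its mean over $B_4$ has $z^0$-derivative $O(\ep)$. This gives the first bound of \eqref{c1}. \QED

\subsection{Proof of Proposition \ref{maximal}}\label{secmax}

\subsubsection{A foliation by maximal graphs}

For a function $u$ on $B_3$, let $X_a=\pr_a+(\pr_au)\pr_0$ and $\bar g_{ab}=\g(X_a,X_b)$. The graph of $u$ is maximal when
\begin{equation}\label{maxeq}
\bar g^{ab}\pr_a\pr_bu=-\bar g^{ab}\big(\Gamma^0_{\mu\nu}-\Gamma^c_{\mu\nu}\pr_cu\big)X_a^\mu X_b^\nu.
\end{equation}
Let $\eta/3\leq s\leq2\eta/3$, and let $\mathcal C_s$ be the set of all $u$ with $\norm{u-s}_{C^1(\bar B_3)}\leq\ep^{1/2}$. For $u\in\mathcal C_s$, the coefficients $\bar g^{ab}$ are within $O(\ep)$ of $\delta^{ab}$, and the right-hand side of \eqref{maxeq} is $O(\psi)$. Evaluate both on $u$, and solve the resulting linear equation with boundary value $s$. By \eqref{c2}, its solution $v$ satisfies
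\begin{equation}\label{w24}
\norm{v-s}_{W^{2,4}(B_3)}\lesssim\ep.
\end{equation}
As $W^{2,4}\subset C^{1,1/4}$, the map $u\mapsto v$ is a continuous compact map from $\mathcal C_s$ to itself. Schauder's theorem gives a solution of \eqref{maxeq}.

Any solution in $\mathcal C_s$ with boundary value $s$ satisfies \eqref{w24}, and so lies in the interior of $\mathcal C_s$. Its graph is contained in the compact set $[\eta/4,3\eta/4]\times\bar B_3$, where $\g$ is smooth. It is therefore smooth up to the boundary, with bounds independent of $s$. From \eqref{c1}, \eqref{c2} and \eqref{w24},
\begin{equation}\label{l4}
\norm{\pr\bar g}_{L^4(B_3)}+\norm{\bar k}_{L^4(B_3)}\lesssim\ep.
\end{equation}

In vacuum, the linearized mean curvature operator is $\Delta_{\bar g}-|\bar k|^2$, acting on the normal velocity. It is invertible under Dirichlet conditions. By the implicit function theorem, a solution therefore belongs to a smooth branch $u_s$.

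The normal velocity of this branch is $\beta=(1+O(\ep))\pr_su_s$. It solves $\Delta_{\bar g}\beta=|\bar k|^2\beta$, with boundary values $1+O(\ep)$. The maximum principle gives $0\leq\beta\leq2$. By \eqref{l4} the right-hand side is then $O(\ep^2)$ in $L^2$, so that $\beta=1+O(\ep)$ by \cite[Theorem 8.16]{GT}. Thus
\begin{equation}\label{speed}
1/2\leq\pr_su_s\leq2.
\end{equation}
In view of \eqref{speed} and of the uniform smooth bounds, the branch converges at an endpoint of its interval of definition, and it can be restarted there. So it is defined for all $s\in[\eta/3,2\eta/3]$.

\subsubsection{Choice of a leaf}

By \eqref{speed} and \eqref{c2},
$$\int_{\eta/3}^{2\eta/3}\!\!\int_{B_3}|\Rm|^2(u_s(z),z)\,dz\,ds\leq2\int_0^\eta\!\!\int_{B_3}|\Rm|^2\lesssim\ep^2.$$
We choose $u=u_s$ such that $\Rm$ is $O(\ep)$ in $L^2$ on its graph. The normal of the graph is close to $\pr_0$, so it does not matter which normal is used to measure $\Rm$. Apply \eqref{bocheq} on the graph, with $\tau=0$ and a cut-off function equal to $1$ on $B_2$. With \eqref{l4}, this gives
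\begin{equation}\label{good}
\norm{\Ric(\bar g)}_{L^2(B_2)}+\norm{\nabla\bar k}_{L^2(B_2)}\lesssim\ep.
\end{equation}

Let $\tilde z$ be the $\bar g$-harmonic functions on $B_2$ with boundary values $z$. By \eqref{l4}, $\norm{\tilde z-z}_{W^{2,4}(B_2)}\lesssim\ep$. So $\tilde z$ is a chart, in which $\bar g_{ab}-\delta_{ab}$ is $O(\ep)$ in $W^{1,4}$. In this chart
$$\bar g^{cd}\pr_c\pr_d\bar g_{ab}=-2\Ric(\bar g)_{ab}+O(|\pr\bar g|^2).$$
Interior $H^2$ estimates, \eqref{l4} and \eqref{good} now give the required bounds. \QED

\subsection{Proof of Proposition \ref{point}}\label{secpoint}

Fix $t_1$ so close to $t_*$ that Theorem \ref{krs} applies to the data of Proposition \ref{maximal} on $P=\{|\tilde z|<1\}$. Let $\mathcal M'$ be the resulting maximal development, and let $Z$ be the future unit normal of its foliation $t'$. From now on, constants may depend on $p$ and $t_1$.

\subsubsection{Embedding in a compact part of $\mathcal M'$}

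By \eqref{c1}, causal curves in our chart satisfy $|dz/dz^0|\leq2$ and have length at most $2\eta$. Hence the set
$$\mathcal W=\{u(z)\leq z^0<\eta,\ |z|\leq1/4\}$$
lies in the domain of dependence $\mathcal D$ of $P$. By the theorem of Choquet-Bruhat and Geroch \cite{CG}, $\mathcal D$ embeds isometrically in $\mathcal M'$. A past directed causal curve of $\mathcal M'$ which starts in $\mathcal W$ remains in $\mathcal D$ until it reaches $P$.

Let $q\in\mathcal W$ be a point which lies in $\{0\leq t'\leq1\}$. The integral curve of $Z$ through $q$, followed back to $P$, has length at least $t'(q)/2$, since $n'\geq1/2$. So $t'(q)\leq4\eta<1$. By continuity along the lines $z=\textrm{const}$, all of $\mathcal W$ lies in $\{t'\leq4\eta\}$. It is thus contained in the compact set $J^+(\bar P)\cap\{0\leq t'\leq1\}$.

Consequently $\D Z$ and all the $\D^m\Rm$ are bounded on $\mathcal W$, when measured in the Riemannian metric associated with $Z$. It remains to compare $Z$ with $T$.

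\subsubsection{A bound on the relative boost}

Let $q=(z^0,z)\in\mathcal W$ with $|z|\leq1/8$. For $|v|\leq1/4$, consider the segment $(z^0-\sigma,z-\sigma v)$, followed for $\sigma\geq0$ until it meets $P$. It stays in $\mathcal W$, and its future tangent $X=\pr_0+v^a\pr_a$ is uniformly timelike. By H\"older's inequality and \eqref{c2}, the mean over $v$ of $\int\phi\,d\sigma$ is at most
$$C\int_0^\eta\sigma^{-1/2}d\sigma\ \sup_{z^0}\norm{\phi}_{L^6(B_4)}\lesssim1.$$
We choose $v$ such that $\int\phi\,d\sigma\lesssim1$.

Along this segment let $b=-\g(X,Z)$, so that $b\geq1/2$. The coordinate components of $Z$ are $O(b)$, and so is the norm of $X$ in the metric associated with $Z$. Since $\D_XX$ has components $O(\phi)$,
$$|Xb|\leq|\g(\D_XX,Z)|+|\g(X,\D_XZ)|\lesssim\phi b+b^2.$$
Furthermore $Xt'=b/n'\geq b$, so that $\int b\,d\sigma\leq1$. On $P$, the vector $Z$ is the normal of the graph, and $b\lesssim1$. Integrating $|X\log b|\lesssim\phi+b$, we obtain $b(q)\lesssim1$, uniformly in $q$.

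Thus $Z$ has bounded components on $\mathcal W\cap\{|z|\leq1/8\}$. So does the unit normal of the leaves $\s_t=\{z^0=\textrm{const}\}$, by \eqref{c1}. The two Riemannian metrics are therefore equivalent on this set, and all the $|\D^m\Rm|$ are bounded on it.

Finally, let $U=\{|z|<1/16\}\subset\s_{t_1}$. The integral curves of $\pr_t$ issued from $U$ remain in $|z|\leq1/16+2\eta<1/8$, and they lie in $\mathcal W$ as soon as $z^0\geq3\eta/4$. The earlier times form a compact subinterval of $[t_0,t_*)$. This proves Proposition \ref{point}. \QED

\section{Proof of Theorem \ref{main}}

If $Q$ is bounded, then Theorem \ref{th2} bounds $\I$ from below, and Theorem \ref{th3} extends the flow. This is the first assertion.

Assume now that the flow does not extend. Suppose first that there is no constant $\rho>0$ for which all the leaves are $\rho$-regular. Then \eqref{reg} fails for a sequence of balls with $r_i\to0$, and these satisfy \eqref{conc} with $\kappa=\ep_0$.

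Suppose next that there is such a $\rho$. By Theorem \ref{th2} and \eqref{balls}, $\I$ is bounded below, and there is $0<\kappa\leq1$ such that $|B_r(x)|\geq\kappa r^3$ on all leaves, for all $x$ and all $r\leq1$. Since the volume is bounded, each leaf is covered by at most $Cr^{-3}$ balls of radius $r$. By Theorem \ref{th3}, $Q$ is unbounded. Hence for every $r\leq1$ some leaf contains a ball with $r\int_{B_r}|\Rm|^2\geq1$. Taking $r=1/i$ gives \eqref{conc}.

In both cases $t_i\to t_*$, because $\g$ is smooth on compact time intervals. \QED

\appendix

\section{Proof of Lemma \ref{boch}}

At a given point, take an orthonormal basis in which $k$ is diagonal, with eigenvalues $\la_1,\la_2,\la_3$. The Gauss equation gives, for the sectional curvatures $K_{ij}$ and for the Ricci tensor,
$$K_{ij}=-\la_i\la_j+O(|\Rm|),\qquad\Ric=k\cdot k-\tau k+O(|\Rm|).$$
As $\la_i^2-\tau\la_i\geq-\tau^2/4$, we obtain \eqref{riclow}. We also have $|\Ric|\leq C(|k|^2+|\Rm|)$.

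By the Codazzi equation,
$$|\nabla k|^2-\nabla_ik_{jl}\nabla^jk^{il}=\frac12\sum_{i,j,l}|\nabla_ik_{jl}-\nabla_jk_{il}|^2\leq C|\Rm|^2.$$
Since $\nabla_ik^{il}=0$, the Ricci identity gives
$$k_{jl}\nabla_i\nabla^jk^{il}=\sum_{i<j}K_{ij}(\la_i-\la_j)^2=|k|^4-\tau\,\tr(k^3)+O(|\Rm||k|^2).$$
Multiply the previous inequality by $\varphi^4$, and integrate its second term by parts. We find
$$\int\varphi^4\big(|\nabla k|^2+|k|^4\big)\leq C\int\varphi^4\big(|\Rm|^2+|\Rm||k|^2+|\tau||k|^3\big)+4\int\varphi^3|\nabla\varphi||k||\nabla k|.$$
Young's inequality and the bound on $|\Ric|$ yield \eqref{bocheq}. For the last assertion, use
$$C\varphi^2|\nabla\varphi|^2|k|^2\leq\frac12\varphi^4|k|^4+\frac{C^2}2|\nabla\varphi|^4$$
and absorb the first term in the left-hand side. \QED

\end{document}
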